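\documentclass[a4paper,runningheads,envcountsect,envcountsame]{llncs}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sm}{\setminus}

\title{Flow Augmentation Works for All Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
Let $f$ be the sum of submodular functions
$f_1,\ldots,f_m\colon2^E\to\mathbb Z_{\ge0}$ given by value oracles,
and let $n=\abs E$. We compute, in $k^{O(k^2)}(nm)^{O(1)}$ time, a
list of sublattices of $2^E$ such that every Pareto optimal set $X$
with $f(X)\le k$ minimizes $f$ over one of them. With one function for
each arc of a digraph, this is the directed flow-augmentation theorem
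of Kim, Kratsch, Pilipczuk, and Wahlstr\"om for minimal cuts. The proof
replaces flows by Dilworth's theorem and a binary search. It follows
that minimizing an arbitrarily weighted sum of the $f_j$ subject to
budgets is fixed-parameter tractable in the total budget $k$, even
under 2-CNF constraints. We also solve the weighted, multi-budget
version of Submodular Multiway Partition with $r$ terminals. The
parameter is $k+r$ for arbitrary submodular functions and $k$ for
connectivity functions.

\keywords{Submodular functions \and Flow augmentation \and
Parameterized algorithms \and Multiway partition \and
Multicriteria optimization}
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $f_1,\ldots,f_m\colon2^E\to\mathbb Z_{\ge0}$ be submodular
functions on an $n$-element set $E$. We call them the \emph{terms} and
write $f$ for their sum. A set $Y$ \emph{dominates} a set $X$ if
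$f_j(Y)\le f_j(X)$ for every $j$. A member $X$ of a family of sets is
\emph{Pareto optimal} if every member that dominates $X$ agrees with
$X$ in all terms. A \emph{lattice} is a family of subsets of $E$ closed
under union and intersection.

We describe lattices by digraphs. Take two new elements $s$ and $t$,
and agree that, for every $X\subseteq E$, the statement $s\in X$ is
true and the statement $t\in X$ is false. If $D$ is a digraph on
$E\cup\{s,t\}$, then the sets that no arc of $D$ leaves form a lattice
$\cL(D)$, and every lattice arises in this way. \emph{Flow
augmentation} is the task of finding a sublattice in which an unknown
Pareto optimal set has become a minimizer of $f$.

The name comes from cuts in digraphs. Let $G$ be a digraph on
$E\cup\{s,t\}$, and take one term for each arc, with value $1$ on the
sets that the arc leaves and $0$ on all others. Then $X$ is Pareto
optimal exactly when the arcs leaving it form an inclusionwise minimal
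$st$-cut. Restricting to $\cL(D)$ amounts to adding the arcs of $D$ to
$G$ with infinite capacity.

For this example, Kim, Kratsch, Pilipczuk, and
Wahlstr\"om~\cite{FA1} showed how to compute
$2^{O(k^4\log k)}(\log n)^{O(k^3)}$ sets of arcs such that each minimal
$st$-cut of size at most $k$ becomes a minimum cut after one of them is
added. Earlier cut algorithms, most of which use important
separators~\cite{Marx06}, push a solution greedily in one direction
and so cannot respect a second objective. Flow augmentation removed
this obstacle. It gave fixed-parameter tractable (FPT) algorithms for
Weighted $st$-Cut and Weighted Directed Feedback Vertex
Set~\cite{FA1}, Weighted Almost 2-SAT~\cite{FA3}, Weighted
Multicut~\cite{KMPSW24}, and Directed Multicut with three terminal
pairs~\cite{Hatzel23}.

Much less is available when the function is given by a value oracle.
A \emph{connectivity function} is an integer-valued symmetric
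submodular function that vanishes on the empty set. Korhonen and
Oum~\cite{KO26} proved that the branch-width of such a function is FPT,
and Oum and Soko\l{}owski~\cite{OS26} described all its sets of value
$k$ by $n^{O(k)}$ simple families. Huynh, Kim, Oum, Sharma, and
Soko\l{}owski~\cite{HKOSS26} proved that Multiway Partition is FPT for
connectivity functions. Their argument is again greedy. They point out
that the graph techniques, flow augmentation among them, rest on paths
and reachability and have no evident counterpart in the oracle setting.

Our main result is that flow augmentation needs neither a graph nor
symmetry. Throughout, $O^*$ hides the time for one value query and a
polynomial in $n$, $m$, and the length of the remaining input. In all
bounds we assume $n,k\ge2$.

\begin{theorem}
\label{thm:main}
Let $\cL$ be a nonempty lattice given by a digraph, and let $k$ be an
integer with $d:=k-\min_{\cL}f\ge0$. In deterministic time
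$O^*(k^{O(k^2)})$ one can compute a list of at most
\[
  (k\log n)^{O(d^2)}
\]
sublattices of $\cL$, on each of which $f$ has minimum at most $k$,
with the following property. For every $X\in\cL$ with $f(X)\le k$,
some lattice $\cL'$ in the list contains $X$, and some minimizer of $f$
over $\cL'$ dominates $X$. In particular, if $X$ is Pareto optimal in
$\cL$, then $X$ itself minimizes $f$ over $\cL'$.
\end{theorem}

For digraphs this gives the deterministic theorem of~\cite{FA1} quoted
above. That paper also has a randomized version whose success
probability does not depend on $n$, and a refinement with witnessing
flows; we do not generalize those. Pareto optimality is needed in the
last sentence of the theorem. For example, $f(X)=\abs X$ has only one
minimizer in each lattice, but $\binom nk$ sets of value $k$.

For the applications, let the terms have nonnegative integer weights
$\omega_1,\ldots,\omega_m$ written in binary. Let their indices be
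partitioned into groups $\Gamma_1,\ldots,\Gamma_q$ with budgets
$k_1,\ldots,k_q\in\mathbb Z_{\ge0}$, and put $k=k_1+\cdots+k_q$.
\emph{Budgeted Submodular Minimization} asks for a set $X\in\cL$ that
solves
\begin{equation}
  \min\ \sum_{j=1}^m\omega_jf_j(X)
  \quad\text{subject to}\quad
  \sum_{j\in\Gamma_i}f_j(X)\le k_i\quad(1\le i\le q),
  \label{eq:problem}
\end{equation}
or for a report that no set meets the budgets.

\begin{theorem}
\label{thm:budget}
\begin{enumerate}
\item[(i)] Budgeted Submodular Minimization can be solved in time
$O^*(k^{O(k^2)})$.
\item[(ii)] It remains FPT in $k$ if $\cL$ is replaced by the set of
solutions of a given 2-CNF formula with variable set $E$.
\end{enumerate}
\end{theorem}

Part~(i) contains Weighted $st$-Cut and Multi-budgeted Cut, which is
NP-hard with two budgets and was shown to be FPT by Kratsch, Li, Marx,
Pilipczuk, and Wahlstr\"om~\cite{KLMPW20}. Now the terms may also be
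matroid connectivity functions, cut-rank functions, or anything else
submodular. To our knowledge, it was not previously known that one can
decide in FPT time whether some $X$ satisfies both $f_1(X)\le k_1$ and
$f_2(X)\le k_2$. (Kakimura and Schlotter~\cite{KS24} study a different
problem on several submodular functions, in which $X$ must be close to
a minimizer of each.) Part~(ii) generalizes Weighted Almost 2-SAT, and
its proof ends with a call to the algorithm of~\cite{FA3} for that
problem.

Next let $t_1,\ldots,t_r\in E$ be distinct terminals. A partition
$P=(P_1,\ldots,P_r)$ of $E$ is \emph{feasible} if $t_i\in P_i$ for all
$i$, and we put $f_j(P)=\sum_if_j(P_i)$. \emph{Budgeted Multiway
Partition} is problem~\eqref{eq:problem} with a feasible partition $P$
in place of $X$.

\begin{theorem}
\label{thm:multiway}
Budgeted Multiway Partition can be solved
\begin{enumerate}
\item[(i)] in time $O^*\bigl((k+r)^{O(k(k+r))}\bigr)$ for arbitrary
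terms, and
\item[(ii)] in time $O^*(k^{O(k^2)})$ if every term is a connectivity
function.
\end{enumerate}
\end{theorem}

The main theorem of~\cite{HKOSS26} treats a single unweighted term,
with better running times, and assumes posimodularity in~(i). It
implies that Hypergraph Multiway Partition is FPT in the
\emph{weighted} objective value. Taking the cut function of each
hyperedge as a term, we can leave the weights out of the parameter.

\begin{corollary}
In a hypergraph with nonnegative integer hyperedge weights, a multiway
partition of minimum weight among those of unweighted value at most $k$
can be found in time $O^*(k^{O(k^2)})$.
\end{corollary}

The constraints in Theorem~\ref{thm:budget} cannot include a prescribed
value of $\abs X$. Oum and Soko\l{}owski~\cite{OS26} asked whether
Minimum Bisection is FPT for all connectivity functions. A standard
hiding argument~\cite{JK82} shows that in the oracle model it is not.

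\begin{proposition}
\label{prop:bisection}
Let $n\ge2k+4$ be even. Deciding, with error probability at most $1/3$,
whether a connectivity function $f$ has a set $X$ with $\abs X=n/2$ and
$f(X)\le k$ requires at least $\frac13\binom{n/2}{k+1}$ queries in the
worst case.
\end{proposition}

Here is the idea behind Theorem~\ref{thm:main}. As in~\cite{FA1}, we
repeatedly add arcs that raise the minimum of $f$ and do not leave the
unknown set $X$. The minimizers of $f$ are described by a preorder on
$E$. In this preorder we find $O(k^2)$ chains, which take the place of
flow paths: a minimizer crosses each chain once, and it dominates every
set that crosses the chains in the same places. The set $X$ crosses
each chain only $O(k)$ times. A binary search selects one of these
crossings, and guessing at most $k$ of its bits isolates it from the
others. If the selected crossings are those of a minimizer, we are
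done. Otherwise two of them are incompatible, and their two chains
supply an augmenting path.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

We use that a submodular function can be minimized over a lattice
$\cL(D)$ in time $O^*(1)$; see~\cite[Chapter~49]{Schrijver03}. Fix a
nonempty lattice $\cL=\cL(D)$. Let $\lambda$ be the minimum of $f$ over
$\cL$, and let $\cM$ be the family of minimizers, which is again a
lattice.

For $u,v\in E\cup\{s,t\}$, write $v\preceq u$ if every member of $\cM$
that contains $u$ also contains $v$. Write $v\prec u$ if in addition
$u\not\preceq v$. This is a preorder with $s\preceq u\preceq t$ for all
$u$. We can compute it, since $v\preceq u$ holds exactly when adding
the arcs $(s,u)$ and $(v,t)$ raises the minimum or empties the lattice.
If $t\not\preceq u$, then
\[
  C_u=\{v\in E:v\preceq u\}
\]
is the smallest member of $\cM$ containing $u$. Taking unions of these
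sets shows that $\cM$ is the lattice of the digraph with an arc $(u,v)$
whenever $v\preceq u$.

A \emph{chain} is a sequence $R=(x_0,\ldots,x_\ell)$ with $x_0=s$,
$x_\ell=t$, and $x_1\prec\cdots\prec x_{\ell-1}$ in $E$. Its
\emph{positions} are $0,\ldots,\ell-1$. Position $i$ is an \emph{exit}
of $X$ if $x_i\in X$ and $x_{i+1}\notin X$, and an \emph{entry} of $X$
if $x_i\notin X$ and $x_{i+1}\in X$. A member of $\cM$ has one exit and
no entry. We begin by showing that entries are costly.

\begin{lemma}
\label{lem:entries}
A set $X\in\cL$ has at most $f(X)-\lambda$ entries on any chain.
\end{lemma}

\begin{proof}
If $X$ has $e\ge1$ entries, then there are elements
$v_1\prec u_1\prec\cdots\prec v_e\prec u_e$ with $v_i\notin X$ and
$u_i\in X$. We show by induction on $e$ that any member of $\cL$ with
$e$ such pairs has value at least $\lambda+e$. For $e=1$ this holds
because $X\notin\cM$. For $e\ge2$ we have $u_1\prec v_2\preceq t$, so
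$C=C_{u_1}$ belongs to $\cM$. The set $X\cap C$ retains the first pair,
and $X\cup C$ retains the other $e-1$. Hence
\[
  f(X)\ge f(X\cap C)+f(X\cup C)-f(C)
  \ge(\lambda+1)+(\lambda+e-1)-\lambda=\lambda+e.
\]
\qed
\end{proof}

To choose the right chains, we need a substitute for the tails of the
arcs in a cut. For $A\subseteq B\subseteq E$, define
\[
  \phi(A,B)=\sum_{j=1}^m\min\{f_j(Y):A\subseteq Y\subseteq B\}.
\]
Each summand is a two-sided version of the terminal closure
of~\cite{HKOSS26}, and is essentially the interpolation of Oum and
Seymour~\cite{OS06}. It is important that each term is minimized
separately. The function $\phi$ is nonnegative, integer-valued,
nondecreasing in $A$, and computable in time $O^*(1)$, and
$\phi(C,C)=f(C)$. Applying the submodularity of each term to the two
minimizing sets gives
\begin{equation}
  \phi(A,B)+\phi(A',B')\ge
  \phi(A\cap A',B\cap B')+\phi(A\cup A',B\cup B').
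  \label{eq:phi}
\end{equation}
For $w\in B\sm A$, let
$\partial_w(A,B)=\phi(A\cup\{w\},B)-\phi(A,B)$. Inequality~\eqref{eq:phi}
for the pairs $(A\cup\{w\},B)$ and $(A',B')$ shows that
\begin{equation}
  \partial_w(A,B)\ge\partial_w(A',B')
  \qquad\text{if }A\subseteq A',\ B\subseteq B',\ w\in B\sm A'.
  \label{eq:returns}
\end{equation}

Fix a linear order of $E$ in which $v$ precedes $w$ whenever
$v\prec w$. For $C\subseteq E$, let $C^{<w}$ consist of the elements of
$C$ that precede $w$, and put
\[
  S(C)=\{w\in C:\partial_w(C^{<w},C)>0\}.
\]
Parts (a) and (b) of the next lemma hold for any linear order.
Certificates like the one in (a) also appear in~\cite{OS26}.

\begin{lemma}
\label{lem:witness}
\begin{enumerate}
\item[(a)] For every $C\subseteq E$ we have $\abs{S(C)}\le f(C)$, and
$f_j(Z)\ge f_j(C)$ for all $j$ and all $Z$ with
$S(C)\subseteq Z\subseteq C$.
\item[(b)] If $w\in C\subseteq C'$ and $w\in S(C')$, then $w\in S(C)$.
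\item[(c)] Let $w\in C\in\cM$, and suppose that no $u\in C$ satisfies
$w\prec u$. If $w\in S(C_w)$, then $w\in S(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The nonnegative integers $\partial_w(C^{<w},C)$, for $w\in C$, sum
to $f(C)-\phi(\varnothing,C)\le f(C)$. This bounds $\abs{S(C)}$.
By~\eqref{eq:returns},
\[
\begin{aligned}
  \phi(S(C),C)-\phi(\varnothing,C)
  &=\sum_{w\in S(C)}\partial_w(S(C)^{<w},C)\\
  &\ge\sum_{w\in S(C)}\partial_w(C^{<w},C)=f(C)-\phi(\varnothing,C).
\end{aligned}
\]
So $\phi(S(C),C)\ge f(C)$. The $j$th summand of $\phi(S(C),C)$ is at
most $f_j(C)$, and therefore equals $f_j(C)$ for every $j$.

(b) This is a special case of~\eqref{eq:returns}.

(c) If $w\preceq s$, then the hypothesis forces $C=C_w$. Otherwise let
$K=\{v\in E:v\preceq w\preceq v\}$. Both $C\sm K$ and $C_w\sm K$ belong
to $\cM$. For $K'\subseteq K$, let
\[
  \alpha=\phi((C\sm K)\cup K',C),\qquad
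  \beta=\phi((C_w\sm K)\cup K',C_w).
\]
Applying~\eqref{eq:phi} to the pair defining $\alpha$ and to
$(C_w,C_w)$ gives $\alpha+\lambda\ge\beta+\lambda$. Applying it to the
pair defining $\beta$ and to $(C\sm K,C\sm K)$ gives
$\beta+\lambda\ge\lambda+\alpha$. Thus $\alpha=\beta$. We use this for
$K'=K^{<w}$ and for $K'=K^{<w}\cup\{w\}$. Every element of $C_w\sm K$
precedes $w$, so together with~\eqref{eq:returns} we obtain
\[
  \partial_w(C^{<w},C)\ge\partial_w((C\sm K)\cup K^{<w},C)
  =\partial_w(C_w^{<w},C_w)>0.
\]
\qed
\end{proof}

The following lemma is our replacement for Menger's theorem.

\begin{lemma}
\label{lem:chains}
In time $O^*(1)$ one can compute at most $2\lambda^2$ chains with the
following property. If $C\in\cM$ and $X\subseteq E$, and on each of
these chains the exit of $C$ is also an exit of $X$, then $C$ dominates
$X$.
\end{lemma}

\begin{proof}
Let $U=\{w\in E:t\not\preceq w\text{ and }w\in S(C_w)\}$. By
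Lemma~\ref{lem:witness}(b), $S(C)\subseteq U$ for all $C\in\cM$. For
$u,v\in U$, write
\[
  v\lhd u\qquad\text{if}\qquad v\preceq u\ \text{ and }\ v\notin S(C_u).
\]
If $v\lhd u$, then $C_u\ne C_v$, because $v\in S(C_v)$, and so
$v\prec u$. If $v\lhd u\lhd u'$, then $v\in C_u\subseteq C_{u'}$, and
Lemma~\ref{lem:witness}(b) gives $v\lhd u'$. Hence $\lhd$ is a strict
partial order.

Let $N$ be a nonempty antichain of $\lhd$, let $N_0$ be the set of its
$\prec$-maximal elements, and let $C=\bigcup_{u\in N}C_u\in\cM$. By
Lemma~\ref{lem:witness}(c), $N_0\subseteq S(C)$, so
$\abs{N_0}\le\lambda$. Each $v\in N$ satisfies $v\preceq u$ for some
$u\in N_0$, and then $v\in S(C_u)$ since $N$ is an antichain. Therefore
$\abs N\le\lambda^2$. By Dilworth's theorem, $U$ can be partitioned in
polynomial time into at most $\lambda^2$ sets totally ordered by
$\lhd$. Adding $s$ and $t$ turns each of them into a chain.

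Let $C\in\cM$ and $w\in S(C)$, and let $u$ follow $w$ on its chain. If
$u\in C$, then $w\lhd u$ and $w\in C_u\subseteq C$, contrary to
Lemma~\ref{lem:witness}(b). So the exit of $C$ on this chain lies
between $w$ and $u$. Consequently, if the exits of $C$ on these chains
are exits of $X$, then $S(C)\subseteq X$, and
Lemma~\ref{lem:witness}(a) gives $f_j(X\cap C)\ge f_j(C)$ for all $j$.

Now repeat the construction for the terms $Y\mapsto f_j(E\sm Y)$ and
the lattice of complements of members of $\cL$. This reverses the
preorder and exchanges $s$ and $t$. Reading the resulting chains
backwards, we get at most $\lambda^2$ further chains, on which the same
hypothesis gives $f_j(X\cup C)\ge f_j(C)$ for all $j$. If the
hypothesis holds on both collections, then
\[
  f_j(X)\ge f_j(X\cap C)+f_j(X\cup C)-f_j(C)\ge f_j(C).
\]
\qed
\end{proof}

It remains to isolate one exit of $X$ on a chain. Let
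$h=\lceil\log_2(n+1)\rceil$, and pad each chain with copies of $t$ so
that its positions are the $h$-bit integers $0,\ldots,2^h-1$. Let
$\cJ_e$ be the family of all sets of positions obtained by prescribing
the values of at most $e$ bits. Then $\abs{\cJ_e}\le(2h+1)^e$.

\begin{lemma}
\label{lem:select}
If $X$ has at most $e$ entries on a chain $(x_i)$, then there are
$J\in\cJ_e$ and $p\in J$ such that, for all $i\in J$,
\[
  i\le p\ \Longrightarrow\ x_i\in X
  \qquad\text{and}\qquad
  i\ge p\ \Longrightarrow\ x_{i+1}\notin X.
\]
In particular, $p$ is an exit of $X$.
\end{lemma}

\begin{proof}
We run a binary search that maintains $x_a\in X$ and $x_b\notin X$,
starting from $a=0$ and $b=2^h$. In each round let $c=(a+b)/2$. If
$x_c\in X$, discard the segment $x_a,\ldots,x_c$ and set $a=c$.
Otherwise discard the segment $x_c,\ldots,x_b$ and set $b=c$. The
search ends at an exit $p$, and each round determines one bit of $p$.

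The two ends of a discarded segment are both in $X$ or both outside
$X$. Call the round \emph{bad} if the segment meets both $X$ and its
complement. In that case the segment contains an entry. Different
rounds discard disjoint sets of positions, so at most $e$ rounds are
bad. Let $J$ consist of the positions that agree with $p$ in the bits
determined by bad rounds.

A position $i\in J\sm\{p\}$ is discarded in the round of the most
significant bit in which it differs from $p$, and this round is not
bad. Hence $x_i$ and $x_{i+1}$ are both in $X$ if $i<p$, and both
outside $X$ if $i>p$. \qed
\end{proof}

These lemmas combine into one augmentation step.

\begin{lemma}
\label{lem:step}
Let $\lambda<k$. One can list at most
$4\lambda^4(2h+1)^{2(k-\lambda)}$ sublattices of $\cL$, each disjoint
from $\cM$, that together contain every $X\in\cL$ which has $f(X)\le k$
and is dominated by no member of $\cM$. This takes time $O^*(1)$
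initially and time $O^*(1)$ for each choice counted in the bound.
\end{lemma}

\begin{proof}
Take the chains of Lemma~\ref{lem:chains}. We make one attempt for each
choice of two of them, $R=(x_i)$ and $R'=(y_i)$, possibly equal, and
two sets $J,J'\in\cJ_{k-\lambda}$. Let $i_1<\cdots<i_g$ be the
positions $i\in J$ for which some $i'\in J'$ satisfies
$y_{i'+1}\preceq x_i$. If there are none, abandon the attempt.
Otherwise put $u_c=x_{i_c}$ and $v_c=y_{i'+1}$, where $i'$ is the
largest member of $J'$ with $y_{i'+1}\preceq u_c$. Output the lattice
obtained by adding to $D$ the arcs
\begin{equation}
  (s,u_1),\ (v_1,u_2),\ (v_2,u_3),\ \ldots,\ (v_{g-1},u_g),\ (v_g,t).
  \label{eq:path}
\end{equation}
Since $v_c\preceq u_c$ for all $c$, a member of $\cM$ in this lattice
would contain $u_1,v_1,u_2,\ldots,v_g$ and finally $t$. So the lattice
is disjoint from $\cM$.

Let $X$ be as in the statement. By Lemma~\ref{lem:entries}, we can
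apply Lemma~\ref{lem:select} with $e=k-\lambda$ to every chain. This
selects an exit of $X$ on each. We claim that there are chains
$R=(x_i)$ and $R'=(y_i)$ whose selected exits $p$ and $p'$ satisfy
\begin{equation}
  y_{p'+1}\preceq x_p.
  \label{eq:conflict}
\end{equation}
Suppose not. Then $t\not\preceq x_p$ for each chain, so the union $C$
of $C_s$ and all the sets $C_{x_p}$ belongs to $\cM$. It contains every
$x_p$ and no $y_{p'+1}$. Its exits are therefore the selected ones, and
$C$ dominates $X$ by Lemma~\ref{lem:chains}, a contradiction.

Consider the attempt made with these two chains and with the sets
$J,J'$ supplied by Lemma~\ref{lem:select}. By~\eqref{eq:conflict},
$p=i_{c^*}$ for some $c^*$. For $c\le c^*$ we have $u_c\in X$. For
$c\ge c^*$ we have $y_{p'+1}\preceq x_p\preceq u_c$, so the index $i'$
defining $v_c$ is at least $p'$, and $v_c\notin X$. Thus each arc
in~\eqref{eq:path} has its head in $X$ or its tail outside $X$, and $X$
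belongs to the lattice we output. \qed
\end{proof}

Theorem~\ref{thm:main} now follows by iteration.

\begin{proof}
Grow a tree of lattices with root $\cL$. A node whose minimum is less
than $k$ receives as children those lattices from Lemma~\ref{lem:step}
that are nonempty and have minimum at most $k$. Output all nodes. The
minimum increases strictly from parent to child, so the tree has depth
at most $d$, and it has at most
\[
  \bigl(1+4k^4(2h+1)^{2d}\bigr)^d=(k\log n)^{O(d^2)}
\]
nodes. Since $d\le k$ and $(\ln n)^K\le K!\,n$ for every $K$, the
running time is $O^*(k^{O(k^2)})$.

Given $X\in\cL$ with $f(X)\le k$, take a deepest node $\cL'$ containing
$X$. If no minimizer over $\cL'$ dominated $X$, then $X$ would not be a
minimizer. The minimum over $\cL'$ would then be less than $k$, and a
child of $\cL'$ would contain $X$. So some minimizer dominates $X$. If
$X$ is Pareto optimal, that minimizer has value $f(X)$. \qed
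\end{proof}

\section{Proof of Theorem~\ref{thm:budget}}
\label{sec:budget}

For part~(i), we apply Theorem~\ref{thm:main} until every budget
function $g_i=\sum_{j\in\Gamma_i}f_j$ is constant.

\begin{proof}
Suppose that some set meets the budgets. Among the optimal solutions,
let $X$ minimize $f$. Every member of $\cL$ that dominates $X$ is also
an optimal solution, so $X$ is Pareto optimal. This remains true in
every sublattice containing $X$, and also when some terms are
duplicated.

Apply Theorem~\ref{thm:main} with the bound $k$, and replace each
lattice in the output by its lattice of minimizers. One of the
resulting lattices contains $X$, and on each of them $f$ has a constant
value $\lambda\le k$. Then, for $i=1,\ldots,q$ in turn, process every
current lattice as follows. Duplicate the terms in $\Gamma_i$, so that
the sum becomes $f+g_i$. Discard the lattice if the minimum of $f+g_i$
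exceeds $\lambda+k_i$. Otherwise apply Theorem~\ref{thm:main} with this
bound, and again pass to the lattices of minimizers. The set $X$
survives in some lattice, and $g_i$ is now constant and at most $k_i$
on each.

Round $i$ has $d\le k_i$, so it multiplies the number of lattices by at
most $(k\log n)^{O(k_i^2)}$. As $\sum_ik_i^2\le k^2$, we end with
$(k\log n)^{O(k^2)}$ lattices, all of whose members meet the budgets.
Minimize the submodular function $\sum_j\omega_jf_j$ over each, and
return the best set found. \qed
\end{proof}

For part~(ii), we use the familiar half-integral relaxation in which a
variable and its negation are independent~\cite{Hochbaum10,IWY16}. Let
$\hat E$ be the set of the $2n$ literals, and put $\bar s=t$ and
$\bar t=s$. For $Z\subseteq\hat E$, define
\[
  Z^*=\{x\in\hat E:\bar x\notin Z\},\qquad
  \hat f_j(Z)=f_j(Z\cap E)+f_j(Z^*\cap E).
\]
The map $Z\mapsto Z^*$ is an involution that exchanges unions and
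intersections. So $\hat f_j$ is submodular and
$\hat f_j(Z^*)=\hat f_j(Z)$. The truth \emph{assignments} are the sets
with $Z=Z^*$, and on them $\hat f_j=2f_j$. We work with these terms and
double all budgets.

The \emph{mirror} of an arc $(x,y)$ is $(\bar y,\bar x)$. An arc leaves
$Z$ exactly when its mirror leaves $Z^*$. We start from the implication
digraph of the formula, and whenever we add an arc, we also add its
mirror. This loses no further assignments, and it keeps $\cL$ and $\cM$
invariant under $*$. Hence $y\preceq x$ if and only if
$\bar x\preceq\bar y$. The assignments in $\cM$ are the solutions of
the 2-CNF formula $\Psi$ that has a clause $x\Rightarrow y$ whenever
$y\preceq x$.

\begin{lemma}
\label{lem:twosat}
In this setting Lemma~\ref{lem:step} holds for all assignments $X$ that
are dominated by no \emph{assignment} in $\cM$, if its bound is
multiplied by four and increased by two.
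\end{lemma}

\begin{proof}
If $\Psi$ is unsatisfiable, then $x\preceq\bar x\preceq x$ for some
$x\in\hat E$~\cite{APT79}. Output two lattices, obtained by adding
$(s,x)$ or $(s,\bar x)$ together with its mirror. Every assignment in
$\cL$ lies in one of them. Neither meets $\cM$, whose members contain
both or neither of $x$ and $\bar x$.

Suppose that $\Psi$ is satisfiable. Make the attempts of
Lemma~\ref{lem:step} for the padded chains $(x_0,\ldots,x_{2^h})$ of
Lemma~\ref{lem:chains} together with their mirror images
$(\bar x_{2^h},\ldots,\bar x_0)$. Given $X$, select $J$ and $p$ on each
original chain by Lemma~\ref{lem:select}. Mirroring complements all
bits of a position. Since $X$ is an assignment, the images of $J$ and
$p$ satisfy the conclusion of that lemma on the mirror image.

Let $Q$ consist of the literals $x_p$ and $\bar x_{p+1}$ for all
original chains. If $\bar y\preceq x$ for some $x,y\in Q$,
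then~\eqref{eq:conflict} holds for two of the chains or mirror images,
and we finish as in Lemma~\ref{lem:step}. Otherwise the literals implied
by $Q$ include no complementary pair, because $z\preceq x$ and
$\bar z\preceq y$ would give $\bar y\preceq x$. In a satisfiable 2-CNF
formula, a consistent set of literals that is closed under implication
extends to a solution. This solution is an assignment in $\cM$ whose
exits are the selected ones. It dominates $X$ by
Lemma~\ref{lem:chains}, a contradiction. \qed
\end{proof}

We also need the following theorem of~\cite{FA3}, which says that
Weighted Almost 2-SAT is FPT. Given a 2-CNF formula with positive
integer clause weights and integers $\kappa$ and $W$, it is FPT in
$\kappa$ to decide whether some assignment violates at most $\kappa$
clauses, of total weight at most $W$. With this we prove
Theorem~\ref{thm:budget}(ii).

\begin{proof}
Run the algorithm for part~(i), except for its final minimization, with
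Lemma~\ref{lem:twosat} in place of Lemma~\ref{lem:step}. An optimal
solution with least value of $f$ is Pareto optimal among the satisfying
assignments, so it survives as before. We obtain $(k\log n)^{O(k^2)}$
lattices in which all assignments meet the budgets. It remains to
minimize $g=\sum_j\omega_j\hat f_j$ over the assignments in one such
lattice $\cM$.

The sum $\sum_j\hat f_j$ is constant and at most $2k$ on $\cM$. So each
term is modular on $\cM$, and so is $g$. It follows that
$g(C)=g(C_s)+\sum_K\pi(K)$ for $C\in\cM$. Here $K$ ranges over the
equivalence classes of $\preceq$ inside $C\sm C_s$, and
$\pi(K)=g(C_w)-g(C_w\sm K)$ for $w\in K$.

Take the at most $8k^2$ chains of Lemma~\ref{lem:chains}, without
padding. If $K$ meets none of them, then $C_w$ and $C_w\sm K$ dominate
each other, so $\pi(K)=0$. Charge every other class to one chain that
meets it. Then, up to an additive constant, $g(C)=\sum_R\pi_R(p_R)$,
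where $p_R$ is the exit of $C$ on the chain $R$ and the integers
$\pi_R(i)$ are explicit partial sums. By adding a constant we may
assume that they are positive.

Give each clause of $\Psi$ weight $W+1$. For each chain $R=(x_i)$ and
each position $i$, add the clause $x_i\Rightarrow x_{i+1}$ with weight
$\pi_R(i)$. A solution of $\Psi$ violates exactly one added clause per
chain, namely the one at its exit. So the theorem of~\cite{FA3} with
$\kappa=8k^2$, combined with binary search on $W$ and self-reduction,
finds a best assignment in $\cM$. \qed
\end{proof}

\section{Proof of Theorem~\ref{thm:multiway}}
\label{sec:multiway}

We reduce to Theorem~\ref{thm:budget}(i) by leaving each element a
choice between only two parts. The reduction branches on isolating
cuts~\cite{DJPSY94} and is in the spirit of the reduction to bipedal
instances of Marx and Razgon~\cite{MR14}. We may assume that $r\ge2$. A
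partition $P'$ \emph{dominates} $P$ if $f_j(P')\le f_j(P)$ for all $j$.

Let $\tilde f(X)=f(X)+f(E\sm X)$. This function is the sum of the $2m$
\emph{symmetrized terms} $f_j(X)$ and $f_j(E\sm X)$. It is symmetric
and submodular, and therefore
\begin{equation}
  \tilde f(X)+\tilde f(Y)\ge\tilde f(X\sm Y)+\tilde f(Y\sm X).
  \label{eq:posi}
\end{equation}
Nonnegative submodular functions are subadditive. So if a partition $P$
meets the budgets, then $\tilde f(P_i)\le\sum_lf(P_l)\le k$ for every
$i$.

A \emph{state} is a tuple $(T_1,\ldots,T_r)$ of disjoint sets with
$t_i\in T_i$. Fix a state. An \emph{$i$-set} is a set that contains
$T_i$ and avoids every other $T_l$. Let $\lambda_i$ be the minimum of
$\tilde f$ over the $i$-sets, call the minimizers \emph{tight}, and let
$B_i$ be the largest tight $i$-set. For $I\subseteq\{1,\ldots,r\}$, let
$W_I$ be the set of elements $v$ with $\{i:v\in B_i\}=I$, and put
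$A_i=W_{\{i\}}$. For disjoint sets $Z$ and $H$, write
$\Delta_j(Z\mid H)=f_j(H\cup Z)-f_j(H)$.

\begin{lemma}
\label{lem:independent}
Each $A_i$ is a tight $i$-set. If $a,b\in I$ are distinct,
$Z\subseteq W_I$, and $A_b\subseteq H\subseteq E\sm(A_a\cup W_I)$, then
$\Delta_j(Z\mid H)=\Delta_j(Z\mid A_b)$ for all $j$.
\end{lemma}

\begin{proof}
Let $X$ be a tight $i$-set and $Y$ a tight $l$-set, where $l\ne i$.
Then $X\sm Y$ is an $i$-set and $Y\sm X$ is an $l$-set, so both are
tight by~\eqref{eq:posi}. Deleting all other $B_l$ from $B_i$ shows
that $A_i$ is tight. Now let $i\in I$ and $\abs I\ge2$. Delete from
$B_i$ the sets $B_l$ for $l\notin I$, and the tight $l$-sets
$B_l\sm B_{l'}$ for all distinct $l,l'\in I$ with $l\ne i$. What
remains is $A_i\cup W_I$, so this set is tight as well.

Put $W=W_I$ and $H^+=E\sm(A_a\cup W)$. By tightness and symmetry,
\[
  \tilde f(A_b\cup W)-\tilde f(A_b)=0
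  =\tilde f(A_a)-\tilde f(A_a\cup W)
  =\tilde f(H^+\cup W)-\tilde f(H^+).
\]
For each symmetrized term, the increment caused by adding $W$ can only
decrease as the base set grows from $A_b$ to $H$ to $H^+$. The sum of
these increments does not decrease, so none of them does. In
particular, $\Delta_j(W\mid H)=\Delta_j(W\mid A_b)$. Finally,
\[
  \Delta_j(W\mid H)=\Delta_j(Z\mid H)+\Delta_j(W\sm Z\mid H\cup Z).
\]
Each summand is at most the corresponding summand with $A_b$ in place
of $H$. Hence equality holds for both. \qed
\end{proof}

Suppose now that $W_\varnothing=\varnothing$. For $\abs I\ge2$, let
$a(I)<b(I)$ be the two smallest members of $I$. For $Y\subseteq E$, let
$P^Y$ be the feasible partition that puts $A_i$ in part $i$, puts
$W_I\cap Y$ in part $b(I)$, and puts $W_I\sm Y$ in part $a(I)$. Apply
Lemma~\ref{lem:witness}(a) to the symmetrized terms. It gives a set
$S_i\subseteq A_i$ of size at most $\lambda_i$ such that, for all $j$,
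\begin{equation}
  f_j(Z)\ge f_j(A_i)\ \text{ and }\ f_j(E\sm Z)\ge f_j(E\sm A_i)
  \quad\text{if }S_i\subseteq Z\subseteq A_i.
  \label{eq:core}
\end{equation}

\begin{lemma}
\label{lem:twochoice}
\begin{enumerate}
\item[(a)] Each function $Y\mapsto f_j(P^Y)$ is submodular.
\item[(b)] Every partition $P$ with $S_i\subseteq P_i$ for all $i$ is
dominated by some $P^Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Build part $i$ of $P^Y$ from $A_i$ by adding its shares of the sets
$W_I$ one at a time. Lemma~\ref{lem:independent} applies to each
addition, so
\[
  f_j(P^Y)=\sum_if_j(A_i)+\sum_{\abs I\ge2}
  \Bigl(\Delta_j(W_I\cap Y\mid A_{b(I)})
       +\Delta_j(W_I\sm Y\mid A_{a(I)})\Bigr).
\]
Every summand is submodular in $Y$.

(b) First, for each $i$ in turn, move all of $A_i$ into $P_i$. Let
$l\ne i$. Both $P_i\cap A_i$ and $A_i\sm P_l$ lie between $S_i$ and
$A_i$, so submodularity and~\eqref{eq:core} give
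\[
\begin{aligned}
  f_j(P_i\cup A_i)&\le f_j(P_i)+f_j(A_i)-f_j(P_i\cap A_i)\le f_j(P_i),\\
  f_j(P_l\sm A_i)&\le f_j(P_l)+f_j(E\sm A_i)-f_j(E\sm(A_i\sm P_l))
  \le f_j(P_l).
\end{aligned}
\]
Thus the move increases no $f_j(P)$. The sets $A_i$ are disjoint, so we
reach a partition with $A_i\subseteq P_i$ for all $i$.

Second, let $\abs I\ge2$, $a=a(I)$, $b=b(I)$, and $l\notin\{a,b\}$.
Move $Z=P_l\cap W_I$ from $P_l$ to $P_b$. The set $H=(P_l\sm Z)\cup A_b$
avoids $A_a\cup W_I$. By submodularity and
Lemma~\ref{lem:independent},
\[
  \Delta_j(Z\mid P_b)\le\Delta_j(Z\mid A_b)=\Delta_j(Z\mid H)
  \le\Delta_j(Z\mid P_l\sm Z).
\]
So this move increases no $f_j(P)$ either. After all such moves, the
partition has the form $P^Y$. \qed
\end{proof}

We can now prove both parts of Theorem~\ref{thm:multiway}.

\begin{proof}
(i) Grow a tree of states, starting from $T_i=\{t_i\}$. Discard a state
if some $\lambda_i$ exceeds $k$. If $W_\varnothing$ is nonempty, pick
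$v\in W_\varnothing$ and create $r$ children, the $l$th of which adds
$v$ to $T_l$. Otherwise do two things.
\begin{itemize}
\item Use Theorem~\ref{thm:budget}(i), with the terms
$Y\mapsto f_j(P^Y)$, to find a best partition of the form $P^Y$ that
meets the budgets. This is possible by Lemma~\ref{lem:twochoice}(a).
\item For each $i$, each $v\in S_i\sm T_i$, and each $l\ne i$, create a
child that adds $v$ to $T_l$.
\end{itemize}
Return the best partition found anywhere in the tree.

Whenever $v$ is added to $T_l$, we have $v\notin B_l$. So $\lambda_l$
increases, and no $\lambda_i$ decreases. The states that are not
discarded thus have depth at most $rk$, and each has at most $r^2k$
children. The running time is $O^*((rk)^{O(rk)}k^{O(k^2)})$, which is
within the stated bound.

Let $P$ be an optimal solution, and take a deepest state with
$T_i\subseteq P_i$ for all $i$. It is not discarded, because
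$\lambda_i\le\tilde f(P_i)\le k$. No child has the same property, so
$W_\varnothing=\varnothing$ and $S_i\subseteq P_i$ for all $i$. By
Lemma~\ref{lem:twochoice}(b), some $P^Y$ dominates $P$. Hence the
algorithm finds an optimal solution.

(ii) Suppose that $r\ge2$ and that some set $Z$ with $f(Z)=0$ contains
exactly one terminal $t_i$. This can be tested by $r$ submodular
minimizations. Then $f_j(Z)=0$ for all $j$. By
\cite[Lemma~3.1]{HKOSS26}, a connectivity function $f_j$ with
$f_j(Z)=0$ satisfies $f_j(X)=f_j(X\cap Z)+f_j(X\sm Z)$ for all $X$, and
its restriction to $E\sm Z$ is a connectivity function.

Given a feasible partition, remove $Z$ from all parts, merge what is
left of $P_i$ into another part, and make $Z$ the $i$th part. By the
identity above and subadditivity, the result dominates the original.
So we may set $P_i=Z$ and delete $Z$ from the instance. Repeat this as
long as possible. If one terminal remains, the instance is trivial.
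Otherwise every part of every feasible partition has value at least
$1$. Then either $r>k$ and no partition meets the budgets, or $r\le k$
and part~(i) takes time $O^*(k^{O(k^2)})$. \qed
\end{proof}

\section{Proof of Proposition~\ref{prop:bisection}}
\label{sec:bisection}

\begin{proof}
Partition $E$ into sets $A$ and $B$ with $\abs A=n/2+k+1$. Let
$\rho(X)=\min\{\abs X,k+1\}$ for $X\subseteq A$. For a $(k+1)$-subset
$Q$ of $A$, let $\rho_Q$ agree with $\rho$, except that $\rho_Q(Q)=k$.
Both are matroid rank functions. Define
\[
  f(X)=\rho(X\cap A)+\rho(A\sm X)-(k+1)
       +(k+1)\,\mathbf 1[\varnothing\ne X\cap B\ne B],
\]
and define $f_Q$ in the same way from $\rho_Q$. These are connectivity
functions.

A bisection of value at most $k$ cannot split $B$. So one of its sides
consists of $B$ and $k+1$ elements of $A$. Such a set has value $k+1$
under $f$, whereas $f_Q(B\cup Q)=k$. Thus $f$ is a no-instance and
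every $f_Q$ is a yes-instance.

A query $X$ distinguishes $f_Q$ from $f$ only if $Q=X\cap A$ or
$Q=A\sm X$. Since $\abs A>2(k+1)$, this happens for at most one $Q$. A
correct algorithm, run on $f$, must for every $Q$ make a distinguishing
query with probability at least $1/3$. Its expected number of queries
is therefore at least $\frac13\binom{\abs A}{k+1}$. \qed
\end{proof}

\subsubsection*{AI Declaration}
The proofs and the text of this paper were produced by an AI system.

\end{document}
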